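\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\title{Rounding Marcus--Spielman--Srivastava interlacing families\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme for the interlacing argument of
Marcus, Spielman, and Srivastava. The input consists of $m$ independent,
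finitely supported positive semidefinite random matrices of any rank. A
randomized algorithm finds an outcome whose sum has norm at most $1+\epsilon$
times the largest root of the mixed characteristic polynomial. It assumes
neither isotropy nor small traces, and its running time is
$2^{\widetilde O(\epsilon^{-2})}$ times a fixed polynomial in the input length.
The earlier rounding algorithm of Anari, Oveis Gharan, Saberi, and Srivastava
(2018) takes time $2^{\widetilde O(m^{1/3})}$. Our theorem extends to
multi-affine stable polynomials. Up to any fixed error, it gives polynomial-time
versions of the interlacing bounds for Kadison--Singer partitions, strongly
Rayleigh measures, and lifts of fixed order of bounded-degree graphs.

For graph signings we also obtain polynomial dependence on $1/\epsilon$. We show
that the repair algorithm of Jadbabaie, Saberi, and Sra (2026) comes within a
factor $1+\epsilon$ of the largest root of the matching polynomial after
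$O(n\epsilon^{-1}\log(2/\epsilon))$ insertion attempts in expectation.
\end{abstract}

\section{Introduction}\label{sec:intro}

The method of interlacing families shows that a random matrix has an outcome
whose largest eigenvalue is at most the largest root of an averaged polynomial.
Marcus, Spielman, and Srivastava used it to obtain bipartite Ramanujan graphs of
every degree~\cite{MSS1} and to solve the Kadison--Singer problem~\cite{MSS2}.
The argument selects the outcome by comparing conditional averages, which are
\#P-hard to compute. We show that an almost equally good outcome can be found in
polynomial time.

Earlier algorithms are of two kinds. The first kind follows the polynomials.
Cohen~\cite{Cohen} did this in polynomial time for unions of random matchings,
where the averages can be computed. Anari, Oveis Gharan, Saberi, and
Srivastava~\cite{AOSS} round an interlacing family of depth $m$, with any fixed
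relative loss, in time $2^{\widetilde O(m^{1/3})}$. Zhang and Zhang~\cite{ZZ}
gave subexponential algorithms in the hyperbolic setting. The authors
of~\cite{AOSS} compare the situation with that of the Lov\'asz local lemma before
its algorithmic proofs, and suggest that a quasipolynomial algorithm may exist.
To our knowledge, their running time has not been improved.

The second kind avoids the polynomials. Ezeunala and Jiang~\cite{EJ},
Kathuria~\cite{Kathuria}, Song and Yue~\cite{SY}, and Jadbabaie, Saberi, and
Sra~\cite{JSS} recently found Kadison--Singer partitions in polynomial time.
Their guarantees are constant multiples of a variance parameter, and are not
relative to the largest root of the given instance. The paper~\cite{JSS} also
signs any bipartite graph at the Ramanujan bound by a repair process, which
Xu~\cite{Xu} has derandomized. It asks whether repair can reach the largest root
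of the matching polynomial, and leaves open an analogue of that process for
general matrices.

Our main result combines the guarantee of the first kind with polynomial running
time. To state it, recall the \emph{mixed characteristic polynomial} of positive
semidefinite (PSD) $d\times d$ matrices,
\begin{equation}\label{eq:mu}
 \mu[A_1,\ldots,A_m](x)=\prod_{i=1}^m(1-\partial_{z_i})
 \det\Big(xI+\sum_iz_iA_i\Big)\Big|_{z=0}.
\end{equation}
Its roots are real and nonnegative. If $X_1,\ldots,X_m$ are independent, finitely
supported PSD matrices with means $A_i$, then some outcome has $\|\sum_iX_i\|$ at
most the largest root. This is proved in~\cite{MSS2} for rank one, and by
Cohen~\cite{CohenRank} and Br\"and\'en~\cite{BrandenKS} for arbitrary rank.

\begin{theorem}[Rounding to the largest root]\label{thm:main}
Let $X_1,\ldots,X_m$ be independent Hermitian PSD random matrices of arbitrary
rank, each given by a finite list of rational values and positive rational
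probabilities. Let $\rho$ be the largest root of $\mu[\E X_1,\ldots,\E X_m]$. Given
a rational $0<\epsilon\le1$, a randomized algorithm finds, with probability at
least $2/3$, values $M_i$ of the $X_i$ such that
\begin{equation}\label{eq:main}
 \Big\|\sum_iM_i\Big\|\le(1+\epsilon)\rho .
\end{equation}
Its bit complexity is $\exp(O(\epsilon^{-2}\log^4(2/\epsilon)))$ times a polynomial
in the input length. The degree of this polynomial does not depend on $\epsilon$.
\end{theorem}

The algorithm is not given $\rho$. Every upper bound on $\rho$, however it is
proved, therefore becomes an algorithmic bound. For example, take rank-one PSD
matrices of trace at most $\delta$ that sum to $I$. For fixed $\delta<1/4$ and
$\epsilon>0$, we split them in polynomial time into two parts, each within
$\sqrt{2\delta(1-2\delta)}+\epsilon$ of $I/2$. Up to $\epsilon$, this is the
existence bound of Bownik, Casazza, Marcus, and Speegle~\cite{BCMS}. The guarantees
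of~\cite{SY,JSS} exceed $1.67\sqrt\delta$, so they are nontrivial only for
$\delta<0.09$.

The obstacle identified in~\cite{AOSS} is the accumulation of error. In
polynomial time we can locate the largest root only coarsely, and we cannot afford
that error at each of $m$ steps. Our algorithm never locates the root. It keeps a
barrier above the roots of the polynomial of the unrounded variables, and chooses
the order of rounding adaptively. Each variable has a \emph{load function}, which
measures its effect on the polynomial of the others. We round a variable only
when its average load is nearly constant near the barrier. Weighting its values by
the slack they leave then makes a barrier potential nonincreasing in expectation.

If no variable qualifies, we raise the barrier slightly. We prove that in this
case the potential has a large logarithmic derivative. It can fall by only a
polynomial factor overall, so the barrier moves by $O(\epsilon)$ in total. A second
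potential, which is never computed, shows that the roots stay at distance
$\gamma\asymp\epsilon^2/\log(2m/\epsilon)$ or more from the barrier. This distance lets
us estimate the loads. We sample them on the negative axis, where they are
expectations under a positive measure, and extrapolate to the barrier. The cost is
$\exp(\widetilde O(\gamma^{-1/2}))$, which is $m^{o(1)}$ for fixed $\epsilon$.

Several ingredients come from earlier work. Moving barriers are due to Batson,
Spielman, and Srivastava~\cite{BSS}. Our weights are an averaged form of the
determinant ratios of~\cite{JSS}. Postponing dangerous variables goes back to
Beck's algorithm for the local lemma~\cite{Beck}. Extrapolation through a
zero-free region is Barvinok's method~\cite{Barvinok}. Chebyshev polynomials are
used in~\cite{AOSS}, which also mentions Markov chains for the coefficients
of~\eqref{eq:mu} and proposes seeking an amortized analysis.

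Our second result addresses the question in~\cite{JSS} about the matching
polynomial. We show that their repair algorithm, without modification, approaches
its largest root in time polynomial in the size of the graph and $1/\epsilon$.

\subsection{Contributions}
\begin{itemize}
\item \textbf{Main result: an approximation scheme for interlacing families.}
Theorem~\ref{thm:main} rounds every instance to within $1+\epsilon$ of its own
largest root. Theorem~\ref{thm:stable} replaces the determinant by a multi-affine
stable polynomial that is accessed only through evaluations.

\item \textbf{Amortizing the loss.}
Lemmas~\ref{lem:round} and~\ref{lem:barrier} show that we can always round a
variable or make progress by moving the barrier, using only coarse estimates.
Theorem~\ref{thm:estimates} supplies these estimates.

\item \textbf{Partitions, dependent choices, and lifts.}
Corollary~\ref{cor:partitions} and Propositions~\ref{prop:SR} and~\ref{prop:lifts}
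make existence theorems of~\cite{MSS2,BCMS,AO,HPS} algorithmic with arbitrarily
small loss.

\item \textbf{Signings at the matching-polynomial bound.}
Theorem~\ref{thm:repair} counts the repair histories of~\cite{JSS} by the
reciprocal of the matching generating function.
\end{itemize}

Sections~\ref{sec:prelim}--\ref{sec:complexity} prove the main theorem.
Section~\ref{sec:applications} contains its applications, and
Section~\ref{sec:repair} treats repair.

\section{Mathematical preliminaries}\label{sec:prelim}

Write $K-i$ for $K\setminus\{i\}$, $t_+=\max\{t,0\}$, and $D_a=\sum_sa_s\partial_s$.
All directions $a\in\R^N$ in this paper have nonnegative coordinates. A number is
\emph{above the roots} of a real-rooted polynomial if it strictly exceeds all of
them. A real polynomial is \emph{stable} if it does not vanish when all its
variables lie in the open upper half-plane. We use three standard facts;
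see~\cite{Wagner} for background.
\begin{enumerate}[label=(S\arabic*)]
\item Differentiation, real translation, real specialization of a variable, and
the substitution $z=ua$ send a stable polynomial to a stable polynomial or to zero.
If $f$ is stable, then $\im(\partial_sf/f)\le0$ when all variables lie in the upper
half-plane.
\item A multi-affine stable $f$ satisfies
$\partial_sf\,\partial_tf\ge f\,\partial_s\partial_tf$ on $\R^N$~\cite{Branden}.
\item Suppose a real rational function has a finite limit $c$ at infinity and
nonpositive imaginary part on the upper half-plane. Then it equals
$c+\sum_\nu\omega_\nu/(x-\nu)$, with real poles $\nu$ and $\omega_\nu\ge0$.
\end{enumerate}

Call $f\in\R[z_1,\ldots,z_N]$ \emph{admissible} if it is multi-affine, stable, and
positive on $\R_{\ge0}^N$. Define
\[
 \alpha_f(a)=\frac{D_af(0)}{f(0)},\qquad
 \lambda_f(a)=\inf\{y>0:\ f(-ta)>0\text{ for }0\le t\le1/y\}.
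\]
The basic example is
\begin{equation}\label{eq:det}
 f(z)=\det\Big(Q+\sum_sz_sB_s\Big),\qquad Q\succ0,\quad B_s\succeq0\text{ of rank at most one}.
\end{equation}
Here $\alpha_f(a)$ and $\lambda_f(a)$ are the trace and the norm of
$Q^{-1/2}(\sum_sa_sB_s)Q^{-1/2}$. The first lemma controls the change in this trace
when we differentiate $f$.

\begin{lemma}[Derivatives]\label{lem:deriv}
Let $f$ be admissible. On $\R^N_{\ge0}$, the ratio $\partial_sf/f$ is nonnegative and
nonincreasing in every coordinate. The derivative $g=\partial_sf$ is zero or
admissible. If $g\ne0$, then $\alpha_g(a)\le\alpha_f(a)$. If in addition $r>0$ and
$f(\cdot-a/r)$ is admissible, then
\begin{equation}\label{eq:influence}
 \alpha_f(a)-\alpha_g(a)\le r .
\end{equation}
\end{lemma}
\begin{proof}
An affine function that is positive on a ray has nonnegative slope, so $g\ge0$ on
the orthant. Monotonicity of $g/f$ is (S2). If $g$ vanishes at a point of the
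orthant, it therefore vanishes on a translate of the orthant, and $g=0$. Otherwise
it is admissible by (S1).

For $g\ne0$ put $\phi(u)=g(ua)/f(ua)$. Then
$\alpha_f(a)-\alpha_g(a)=-\phi'(0)/\phi(0)\ge0$. By (S1) and (S3),
$\phi(u)=c+\sum_\nu\omega_\nu/(u+\nu)$ with $c,\omega_\nu\ge0$. The last hypothesis
gives $f(ua)>0$ for $u\ge-1/r$, so every $\nu$ exceeds $1/r$. Hence
$-\phi'(0)=\sum_\nu\omega_\nu/\nu^2\le r\phi(0)$.
\end{proof}

Now fix directions $w_1,\ldots,w_m$. For admissible $f$ and $K\subseteq[m]$, put
\begin{equation}\label{eq:load}
 F_K(x,z)=\prod_{i\in K}(x-D_{w_i})f(z),\qquad p_K(x)=F_K(x,0),\qquad
 \sigma_{K,a}(x)=\frac{D_aF_K(x,0)}{p_K(x)} .
\end{equation}
We call $\sigma_{K,a}$ the \emph{load function} of $a$. It is linear in $a$. A
superscript indicates that $f$ is replaced by another polynomial.

\begin{lemma}[Load functions]\label{lem:load}
The polynomial $p_K$ has degree $|K|$, leading coefficient $f(0)$, and nonnegative
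real roots. There are weights $\omega_\nu\ge0$, indexed by these roots, such that
\begin{equation}\label{eq:fractions}
 \sigma_{K,a}(x)=\alpha_f(a)+\sum_\nu\frac{\omega_\nu}{x-\nu}.
\end{equation}
For $i\in K$ we have
\begin{equation}\label{eq:recurrence}
 p_K=(x-\sigma_{K-i,w_i})\,p_{K-i},\qquad p_K'=\sum_{j\in K}p_{K-j}.
\end{equation}
If $r$ is above the roots of $p_K$, then it is above the roots of $p_{K-i}$, and
$\sigma_{K-i,w_i}(r)<r$.
\end{lemma}
\begin{proof}
If $F(x,z)$ is stable, then by (S1) $x-D_{w_i}F/F$ has positive imaginary part when
all variables lie in the upper half-plane. Thus $F_K$ is stable by induction, and
$p_K$ is real-rooted. All derivatives of $f$ at $0$ are nonnegative, so $p_K$ has no
negative root. Letting $z\to0$ in (S1) and applying (S3)
gives~\eqref{eq:fractions}. The identities~\eqref{eq:recurrence} follow from the
definition.

Let $\nu$ be the largest root of $p_{K-i}$, if there is one. If $\sigma_{K-i,w_i}$ is
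regular at $\nu$, then $p_K(\nu)=0$. Otherwise $x-\sigma_{K-i,w_i}(x)\to-\infty$ as
$x\downarrow\nu$, and $p_K$ has a root above $\nu$. In both cases $\nu<r$. The last
inequality follows because $p_K(r)$ and $p_{K-i}(r)$ are positive.
\end{proof}

Rounding a variable will translate $f$. For functions analytic at $r$, write
$A\ll B$ if every coefficient of $B-A$, expanded in powers of $r-x$, is nonnegative.
By~\eqref{eq:fractions}, $0\ll\sigma_{K,a}$ whenever $r$ is above the roots of $p_K$.
The next lemma is a coefficientwise version of the principle that higher rank is
no worse than rank one~\cite{CohenRank,BrandenKS}.

\begin{lemma}[Translation]\label{lem:shift}
Suppose $r$ is above the roots of $p_K$ and $\sigma_{K,a}(r)<1$. Then
$\tilde f=f(\cdot-a)$ is admissible, $r$ is above the roots of $p_K^{\tilde f}$, and
\begin{equation}\label{eq:shift}
 \log\big(p_K/p_K^{\tilde f}\big)\ll-\log(1-\sigma_{K,a}).
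\end{equation}
\end{lemma}
\begin{proof}
We suppress $K$ and induct on the support of $a$, the case $a=0$ being trivial.
Write $a=v+v'$ with $v=a_se_s\ne0$, and put $g=f(\cdot-v)=f-D_vf$. On the orthant,
$D_vf/f\le\alpha_f(v)\le\sigma_v(r)<1$, so $g$ is admissible. The polynomial
$p^g=(1-\sigma_v)p$ is positive on $[r,\infty)$. Moreover,
\[
 \sigma^g_{v'}=\frac{\sigma_{v'}-\tau}{1-\sigma_v},\qquad
 \tau(x)=\frac{D_vD_{v'}F(x,0)}{p(x)}.
\]
We claim that $0\ll\tau$. This is clear if $\partial_sf=0$. Otherwise $\partial_sf$ is
admissible and $p^{\partial_sf}=\sigma_{e_s}p$ is positive on $[r,\infty)$. Then both
factors of $\tau=\sigma_v\,\sigma_{v'}^{\partial_sf}$ have nonnegative coefficients.

It follows that $0\ll\sigma^g_{v'}\ll\sigma_{v'}/(1-\sigma_v)$, and the last function
is less than one at $r$. The induction hypothesis applies to $g$ and $v'$. It gives
the first two assertions and
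\[
 \log\frac{p}{p^g}+\log\frac{p^g}{p^{\tilde f}}
 \ll-\log(1-\sigma_v)-\log\Big(1-\frac{\sigma_{v'}}{1-\sigma_v}\Big)
 =-\log(1-\sigma_a).\qedhere
\]
\end{proof}

\section{The main proof}\label{sec:core}

We prove Theorem~\ref{thm:main} in the following more general form. This section
analyzes the algorithm, assuming access to estimates of the loads.
Section~\ref{sec:complexity} computes the estimates.

\begin{theorem}[Rounding for stable polynomials]\label{thm:stable}
Let $f$ be a rational admissible polynomial that can be evaluated at rational
points in polynomial time. Let $\xi_1,\ldots,\xi_m$ be independent random vectors in
$\R^N_{\ge0}$, given by finite lists of rational values and positive rational
probabilities. Put $w_i=\E\xi_i$ and let $\rho$ be the largest root of $p_{[m]}$.
Within the time bound of Theorem~\ref{thm:main}, a randomized algorithm finds values
$a_i$ of the $\xi_i$ that satisfy $\lambda_f(\sum_ia_i)\le(1+\epsilon)\rho$ with
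probability at least $2/3$.
\end{theorem}

To deduce Theorem~\ref{thm:main}, use symmetric Gaussian elimination to write each
value of each $X_i$ as a sum of rational rank-one PSD matrices $B_s$.
Take~\eqref{eq:det} with $Q=I$, and let $\xi_i$ be the indicator vector of the pieces
of $X_i$. Then $\lambda_f(\sum_i\xi_i)=\|\sum_iX_i\|$. Homogeneity of the determinant
gives $p_{[m]}(x)=x^{m-d}\mu[\E X_1,\ldots,\E X_m](x)$, so the largest roots agree.

\subsection{Normalization and the potentials}

Assume that $\rho\le1$; Section~\ref{sec:total} finds the correct scale. Set
\begin{equation}\label{eq:parameters}
 \begin{gathered}
 \eta=\frac1{\lceil12/\epsilon\rceil},\qquad y=1+10\eta,\qquad
 L=\Big\lceil\log_2\frac{40m}\eta\Big\rceil,\\
 R=\frac{15L}\eta,\qquad\theta=\frac\eta R,\qquad
 q=2L,\qquad J=\Big\lceil\log_2\frac q\eta\Big\rceil .
 \end{gathered}
\end{equation}
Thus $\eta\le1/12$, $y<2$, $2\le J<q$, and $q2^{-J}\le\eta$.

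A \emph{state} consists of the current translate of the input polynomial, still
denoted $f$, the set $K$ of unrounded indices, and a barrier
$r\in[1+\eta,1+2\eta]$. It is \emph{safe} if $f$ is admissible and every root of $p_K$
is at most $r-\theta/4$. For a real-rooted $p$ with $r$ above its roots, define
\begin{equation}\label{eq:Phi}
 \Phi_j(p)=\sum_{p(\nu)=0}\Big(\frac\theta{r-\nu}\Big)^j,\qquad\text{so that}\qquad
 \log\frac{p(r)}{p(r-\theta u)}=\sum_{j\ge1}\Phi_j(p)\frac{u^j}j .
\end{equation}
Roots are counted with multiplicity. We abbreviate $\Phi_j=\Phi_j(p_K)$. The
potential $\Psi=\Phi_1+\cdots+\Phi_J$ limits the motion of the barrier. The potential
$\Phi_q$ keeps the state safe.

The algorithm uses the first $J+1$ Taylor coefficients of the loads. For $i\in K$ and
a value $a$ of $\xi_i$, write
\[
 \sigma_{K-i,a}(r-\theta u)=\sum_{j\ge0}c_{i,j}(a)u^j,\qquad
 \bar c_{i,j}=\E\,c_{i,j}(\xi_i),
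\]
\[
 C_i(a)=\sum_{j=0}^Jc_{i,j}(a),\qquad \ell_i=\sum_{j=1}^J\bar c_{i,j}.
\]
In a safe state these numbers are nonnegative, and $\bar c_{i,0}<r<2$ by
Lemma~\ref{lem:load}. Estimates are \emph{valid} if, for all $i$ and $a$,
\begin{equation}\label{eq:valid}
 C_i(a)\le\widehat C_i(a)\le(1+\eta)C_i(a),\qquad|\widehat\ell_i-\ell_i|\le\eta .
\end{equation}
An index is \emph{light} if $\widehat\ell_i\le2\eta$.

\begin{center}
\fbox{\begin{minipage}{0.93\linewidth}
\begin{algorithm}[Adaptive rounding]\label{alg:main}
Start with $K=[m]$ and $r=1+\eta$. While $K\ne\emptyset$, do the following.
\begin{enumerate}
\item Compute all estimates $\widehat C_i(a)$ and $\widehat\ell_i$, with fresh
randomness (Theorem~\ref{thm:estimates}).
\item If there is a light index, let $i$ be the first one. Draw $a_i=a$ with
probability proportional to
\[
 \Pr(\xi_i=a)\,\big(y-\widehat C_i(a)\big)_+ .
\]
Replace $f$ by $f(\cdot-a_i/y)$ and $K$ by $K-i$.
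\item If there is no light index, increase $r$ by $\theta$. Report failure if this is
the $R$th increase.
\end{enumerate}
Return $a_1,\ldots,a_m$.
\end{algorithm}
\end{minipage}}
\end{center}

\subsection{Rounding a light index}

By Lemma~\ref{lem:shift}, the effect of a translation on the potentials is bounded by
coefficients of a logarithm. The next lemma compares them with the linear term of
that logarithm. Its second bound controls order $q$ under a size assumption on only
the first $J$ orders. This is why the algorithm need not compute $\Phi_q$.

\begin{lemma}[Coefficient bounds]\label{lem:coeff}
Let $b_j=\int t^j\,d\kappa(t)$ for a finitely supported positive measure $\kappa$ on
$[0,\infty)$, and suppose $\beta=b_1+\cdots+b_J<1$. Put $b(u)=\sum_{j\ge1}b_ju^j$ and
$-\log(1-b(u))=\sum_{j\ge1}h_ju^j/j$. Then
\begin{equation}\label{eq:coeff}
 \sum_{j=1}^Jh_j\le\sum_{j=1}^J\frac{jb_j}{1-\beta},\qquad
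 h_q\le\frac{qb_q}{(1-\eta)(1-\beta)}+q2^{q+1}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\sum_jh_ju^j=ub'(u)/(1-b(u))$. Truncating $b$ at degree $J$ preserves
$h_1,\ldots,h_J$ and leaves all coefficients nonnegative. Setting $u=1$ then gives the
first bound.

For the second, let $\varrho=\max\{2,b_q^{1/(q-J)}\}$. Since $b_J\le1$ and
$b_q\le\varrho^{q-J}$, H\"older's inequality gives $b_j\le\varrho^{j-J}$ for
$J\le j\le q$. Consequently
\[
 B:=\sum_{j=1}^qb_j\varrho^{-j}\le\frac\beta2+q2^{-J}\le\frac\beta2+\eta,
 \qquad 1-B\ge\max\big\{\tfrac14,\ (1-\eta)(1-\beta)\big\}.
\]
Expand
\[
 \frac{h_q}q=\sum_{n\ge1}\frac1n\sum_{j_1+\cdots+j_n=q}b_{j_1}\cdots b_{j_n}.
\]
Since $\sum_{j\le J}b_j2^{-j}\le1/2$, the terms with all parts at most $J$ contribute at
most $2^q\sum_n2^{-n}/n\le2^q$. Write each remaining product as
$\varrho^q\prod_lb_{j_l}\varrho^{-j_l}$ and mark a part larger than $J$. The mark has $n$
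possible positions. Its factor is at most $\varrho^{-J}$, and its size is determined by
the other parts. These terms therefore contribute at most
\[
 \varrho^{q-J}\sum_{n\ge1}B^{n-1}\le\frac{b_q+2^{q-J}}{1-B}
 \le\frac{b_q}{(1-\eta)(1-\beta)}+2^q .\qedhere
\]
\end{proof}

The weights in step~2 cancel the denominators $1-\beta$. What remains is linear in the
chosen value, and removing the index from $K$ pays for its mean.

\begin{lemma}[Rounding step]\label{lem:round}
Suppose the state is safe, the estimates are valid, and $i$ is light. Then the draw in
step~2 is well defined. After the step, $f$ is admissible and $r$ is above the roots of
$p_K$. Averaging over the draw,
\begin{equation}\label{eq:round}
 \E\Psi^{\rm new}\le\Psi,\qquad\E\Phi_q^{\rm new}\le\Phi_q+q2^{q+1}.
\end{equation}
\end{lemma}
\begin{proof}
Suppress the index $i$ on $c$, $\bar c$, $C$, and $\ell$. The normalizing constant is
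$Z=\E(y-\widehat C(\xi_i))_+\le2$. Since $\ell\le3\eta$ and $\bar c_0<2$,
\[
 Z\ge y-(1+\eta)(\bar c_0+\ell)\ge y-\bar c_0-6\eta .
\]
Hence $(1-\eta)Z\ge y-\bar c_0-8\eta\ge r-\bar c_0>0$. Every value $a$ that can be
drawn has $C(a)\le\widehat C(a)<y$. For each $j\ge1$, the drawn value therefore satisfies
\begin{equation}\label{eq:cancel}
 \E\frac{c_j(a_i)}{y-C(a_i)}\le\frac{\bar c_j}Z\le(1-\eta)\frac{\bar c_j}{r-\bar c_0}.
\end{equation}

We split the step into the removal of $i$ and the translation of $f$.
By~\eqref{eq:recurrence} and~\eqref{eq:Phi},
\[
 \sum_{j\ge1}\big(\Phi_j-\Phi_j(p_{K-i})\big)\frac{u^j}j
 =-\log\Big(1-\frac{\theta u+\sum_{j\ge1}\bar c_ju^j}{r-\bar c_0}\Big).
\]
Keeping only the linear term of the logarithm gives
\begin{equation}\label{eq:removal}
 \Phi_j(p_{K-i})\le\Phi_j-\frac{j\bar c_j}{r-\bar c_0}.
\end{equation}

For a drawn value $a$ we have $\sigma_{K-i,a/y}(r)=c_0(a)/y<1$. Lemma~\ref{lem:shift}
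thus gives admissibility and the assertion about roots. For $j\ge1$ put
$b_j=c_j(a)/(y-c_0(a))$. These numbers are moments, because~\eqref{eq:fractions} gives
\[
 c_j(a)=\sum_\nu\frac{\omega_\nu}{r-\nu}\Big(\frac\theta{r-\nu}\Big)^j\qquad(j\ge1).
\]
In the notation of Lemma~\ref{lem:coeff}, $(1-\beta)(y-c_0(a))=y-C(a)>0$.
Inequality~\eqref{eq:shift} says that $\Phi_j^{\rm new}\le\Phi_j(p_{K-i})+h_j$. Since
$b_j/(1-\beta)=c_j(a)/(y-C(a))$, inequalities~\eqref{eq:coeff} and~\eqref{eq:cancel} give
\[
 \E\sum_{j=1}^Jh_j\le\sum_{j=1}^J\frac{j\bar c_j}{r-\bar c_0},\qquad
 \E h_q\le\frac{q\bar c_q}{r-\bar c_0}+q2^{q+1}.
\]
Adding~\eqref{eq:removal} proves~\eqref{eq:round}.
\end{proof}

\subsection{Barrier moves and completion of the rounding}

When no index is light, all the average loads vary quickly near the barrier. Summing
over the indices transfers this variation to the potential.

\begin{lemma}[Barrier step]\label{lem:barrier}
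Suppose the state is safe, the estimates are valid, and no index is light. Then step~3
gives $\Psi^{\rm new}\le(1-\eta/15)\Psi$ and $\Phi_q^{\rm new}\le\Phi_q$.
\end{lemma}
\begin{proof}
Every $\ell_i$ exceeds $\eta$. Put $d_i=r-\bar c_{i,0}\in(0,2)$. By~\eqref{eq:recurrence},
\[
 \sum_{j\ge0}\Phi_{j+1}u^j=\theta\,\frac{p_K'(r-\theta u)}{p_K(r-\theta u)}
 =\sum_{i\in K}\frac\theta{d_i-\theta u-\sum_{j\ge1}\bar c_{i,j}u^j}.
\]
Comparing coefficients gives $\Phi_1=\sum_i\theta/d_i$ and
\[
 \Sigma:=\sum_{j=1}^J\Phi_{j+1}\ge\sum_{i\in K}\frac{\theta\ell_i}{d_i^2}\ge\frac\eta2\Phi_1 .
\]
Thus $\Psi\le\Phi_1+\Sigma\le3\Sigma/\eta$. The step replaces each number
$t=\theta/(r-\nu)$ by $t/(1+t)$, which decreases $\Phi_q$. Safety gives $t\le4$, so $t^j$
decreases by at least $t^{j+1}/(1+t)\ge t^{j+1}/5$. Therefore $\Psi$ decreases by at least
$\Sigma/5\ge\eta\Psi/15$.
\end{proof}

\begin{proposition}[Success probability]\label{prop:success}
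Suppose $\rho\le1$, and suppose that in each safe state the estimates are invalid with
probability at most $1/(10(m+R))$. With probability at least $7/10$,
Algorithm~\ref{alg:main} visits only safe states, obtains only valid estimates, and
returns values with $\lambda_f(\sum_ia_i)<y$ for the input polynomial $f$.
\end{proposition}
\begin{proof}
There are at most $m+R$ iterations. Freeze the process when it returns, fails, reaches an
unsafe state, or obtains invalid estimates. The last event has probability at most $1/10$.
Let $n$ count the barrier moves so far. By Lemmas~\ref{lem:round} and~\ref{lem:barrier},
\[
 U=(1-\eta/15)^{-n}\,\Psi,\qquad V=\Phi_q+|K|\,q2^{q+1}
\]
are well defined and are nonnegative supermartingales. Initially every root satisfies
$\theta/(r-\nu)\le1/R$. So the initial state is safe, with $U\le2m/R$ and $V\le4mq2^q$.

At failure, $n=R$ and $K\ne\emptyset$. Then $\Psi\ge\theta/2=\eta/(2R)$, and hence
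$U\ge e^L\eta/(2R)$. By Markov's inequality this has probability at most
$(4m/\eta)e^{-L}\le1/10$. On reaching an unsafe state, $V\ge\Phi_q>4^q$. This has
probability at most $4mq2^{-q}\le4m2^{-L}\le1/10$.

In the remaining case the algorithm returns, and $f(\cdot-\sum_ia_i/y)$ is admissible. In
particular $f(-t\sum_ia_i)>0$ for $0\le t\le1/y$.
\end{proof}

\section{Computational complexity}\label{sec:complexity}

It remains to implement step~1. At the barrier, a load is a ratio of alternating sums. On
the negative axis it is an average with positive weights. We estimate it there and use
safety to carry the estimate to the barrier.

\begin{theorem}[Cost of the estimates]\label{thm:estimates}
In a safe state of Algorithm~\ref{alg:main}, valid estimates can be computed with failure
probability at most $1/(10(m+R))$. The time is a polynomial in the input length times
\begin{equation}\label{eq:cost}
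 \exp\big(O(\eta^{-1}\sqrt L\,\log^2(L/\eta))\big).
\end{equation}
\end{theorem}

\subsection{Sampling on the negative axis}

For a set $S$ of coordinates, $\prod_{s\in S}\partial_sf(z)$ is the coefficient of $u^{|S|}$
in $f(z+u\one_S)$. Univariate interpolation therefore computes any mixed derivative of any
rational translate of $f$ in polynomial time.

\begin{lemma}[Sampling a load]\label{lem:sample}
Let $f$ be admissible and let $2$ be above the roots of $p_K$. For rational $x\le-8$ and
$a$, and $0<\zeta,\zeta'<1$, we can estimate $\sigma_{K,a}(x)$ within $\zeta\alpha_f(a)$ with
failure probability at most $\zeta'$. The time is polynomial in the bit length of the data,
$1/\zeta$, and $\log(1/\zeta')$.
\end{lemma}
\begin{proof}
If $K=\emptyset$, the load equals $\alpha_f(a)$. Otherwise put $t=-1/x\le1/8$ and
$w=\sum_{i\in K}w_i$. Lemma~\ref{lem:load} gives $\alpha_f(w_i)\le\sigma_{K-i,w_i}(2)<2$. By
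Lemma~\ref{lem:shift}, removing $i$ and translating by $w_i/2$ preserves both hypotheses of
the present lemma. Repeating this shows that $f(\cdot-w/2)$ is admissible.

For a partial map $\chi$ from $K$ to $[N]$, define
\[
 f_\chi=\prod_{i\in\operatorname{dom}\chi}\partial_{\chi(i)}f,\qquad
 \pi(\chi)\propto f_\chi(0)\prod_{i\in\operatorname{dom}\chi}t\,(w_i)_{\chi(i)}.
\]
By Lemma~\ref{lem:deriv}, each $f_\chi$ is zero or admissible, and the support of $\pi$ is
closed under restriction. Expanding $F_K(x,z)=x^{|K|}\prod_i(1+tD_{w_i})f(z)$ gives
\begin{equation}\label{eq:average}
 \sigma_{K,a}(x)=\E_{\chi\sim\pi}\,\alpha_{f_\chi}(a),\qquad
 0\le\alpha_{f_\chi}(a)\le\alpha_f(a).
\end{equation}

We sample $\pi$ by the following chain, started at the empty map. Choose $i\in K$
uniformly. If $i$ is assigned, erase its value. Otherwise assign it the value $s$ with
probability $t(w_i)_s\alpha_{f_\chi}(e_s)$, and do nothing with the remaining probability.
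The assignment probabilities sum to at most $t\alpha_f(w_i)\le1/4$. The chain is irreducible
and reversible with respect to $\pi$.

Apply path coupling~\cite{BD} with the graph metric in which one assignment or erasure has
length one. The diameter is at most $2|K|$. Let $\chi'$ extend $\chi$ at the single index
$i_0$, and choose the same $i$ in both copies. If $i=i_0$, they meet with probability at
least $3/4$ and otherwise remain adjacent. If $i$ is assigned in both, they remain adjacent.
If $i$ is assigned in neither, each assignment is at most as likely in $\chi'$ as in $\chi$,
by Lemma~\ref{lem:deriv}. We couple the assignments so that the distance increases, by at
most one, with probability at most $t(\alpha_{f_\chi}(w_i)-\alpha_{f_{\chi'}}(w_i))$.

The polynomial $f_\chi(\cdot-w/2)$ is a nonzero derivative of an admissible polynomial, so it
is admissible. By~\eqref{eq:influence}, the probabilities of an increase sum over $i$ to at
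most $2t\le1/4$. The expected distance after one step is thus at most $1-1/(2|K|)$. Hence
$O(|K|\log(2|K|/\zeta))$ steps bring the chain within $\zeta/2$ of $\pi$ in total variation.
By~\eqref{eq:average} and Hoeffding's inequality, $O(\zeta^{-2}\log(2/\zeta'))$ independent
runs suffice.
\end{proof}

\subsection{Extrapolating to the barrier}

\begin{proof}[Proof of Theorem~\ref{thm:estimates}]
Fix $i$ and $a$, and put $\sigma=\sigma_{K-i,a}$ and $\gamma=\theta/4$. By safety and
Lemma~\ref{lem:load}, the roots $\nu$ of $p_{K-i}$ lie in $[0,r-\gamma]$. For an integer
$k\ge2$, let $T_k$ be the Chebyshev polynomial of degree $k$, and set
\[
 T(x)=T_k\Big(\frac{2x}{r-\gamma}-1\Big),\qquad
 x_l=-8(k+1+l)\quad(0\le l\le k),\qquad W(x)=\prod_{l=0}^k(x-x_l).
\]
Let $P$ be the polynomial of degree at most $k$ that interpolates $T\sigma$ at the nodes $x_l$.
By~\eqref{eq:fractions}, $T\sigma$ is a polynomial of degree at most $k$ plus
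$\sum_\nu\omega_\nu T(\nu)/(x-\nu)$. The interpolant of $1/(x-\nu)$ is
$(1-W(x)/W(\nu))/(x-\nu)$. Therefore
\begin{equation}\label{eq:interp}
 \sigma(x)-\frac{P(x)}{T(x)}
 =\sum_\nu\frac{\omega_\nu}{x-\nu}\cdot\frac{T(\nu)}{T(x)}\cdot\frac{W(x)}{W(\nu)}.
\end{equation}

We bound this on the complex disc $|x-r|\le\gamma/2$. There $|x-\nu|\ge(r-\nu)/2$. Also
$|x|\le2$, so $|W(x)/W(\nu)|\le(1+\frac1{4(k+1)})^{k+1}<2$. We have $|T(\nu)|\le1$. Since all
zeros of $T$ lie in $[0,r-\gamma]$,
\[
 |T(x)|\ge T(r-\gamma/2)\ge T_k(1+\gamma/2)\ge\tfrac12(1+\sqrt\gamma)^k .
\]
Thus~\eqref{eq:interp} has modulus at most $8(1+\sqrt\gamma)^{-k}\sigma(r)$.

Now estimate each $\sigma(x_l)$ by Lemma~\ref{lem:sample}, with error at most
$\zeta\alpha_f(a)\le\zeta\sigma(r)$. Let $\widehat P$ be the resulting interpolant. The numbers
$|T(x_l)|$ are at most $k^{O(k)}$, and so are the Lagrange basis polynomials on the disc. Hence
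on the disc
\[
 |\sigma-\widehat P/T|\le\big(8(1+\sqrt\gamma)^{-k}+k^{O(k)}\zeta\big)\sigma(r).
\]
Since $\gamma=\eta^2/(60L)$ and $J=O(\log(L/\eta))$, the right side is at most
$8^{-J-1}\eta\,\sigma(r)/4$ for suitable
\[
 k=O\big(\eta^{-1}\sqrt L\,\log(L/\eta)\big),\qquad\zeta=k^{-O(k)}.
\]

Let $\widehat c_{i,j}(a)$ be the Taylor coefficients of $(\widehat P/T)(r-\theta u)$, computed
exactly for $j\le J$. The disc corresponds to $|u|\le1/8$, so Cauchy's estimates give
\[
 \sum_{j=0}^J|\widehat c_{i,j}(a)-c_{i,j}(a)|\le\frac\eta4\,c_{i,0}(a).
\]
Take $\widehat C_i(a)=(1+\eta/2)\sum_{j=0}^J\widehat c_{i,j}(a)$ and
$\widehat\ell_i=\E\sum_{j=1}^J\widehat c_{i,j}(\xi_i)$. These satisfy~\eqref{eq:valid}, because
$c_{i,0}(a)\le C_i(a)$ and $\bar c_{i,0}<2$. Choose $\zeta'$ by a union bound over indices, values,
and nodes. The total time is polynomial in the input length and $k^k$, which
gives~\eqref{eq:cost}.
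\end{proof}

\subsection{Total work and the unknown scale}\label{sec:total}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The roots of $p_{[m]}$ are nonnegative and sum to $\tau=\sum_i\alpha_f(w_i)$, so
$\tau/m\le\rho\le\tau$. If $\tau=0$, Lemma~\ref{lem:deriv} shows that $f$ is constant along every
value of every $\xi_i$, and any outcome works.

Otherwise consider the $O(\eta^{-1}\log(2m))$ guesses $g=\tau(1+\eta)^{-j}$ in $[\tau/m,\tau]$. For
each guess, run Algorithm~\ref{alg:main} on the vectors $\xi_i/g$. Abandon a run if an operation is
undefined or if it exceeds the time allowed by Theorem~\ref{thm:estimates}. Undo the scaling of each
output, and test whether $\lambda_f(\sum_ia_i)<yg$ by applying Sturm's theorem to $f(-t\sum_ia_i)$.
Return the output of the smallest guess that passes. Some guess lies in $[\rho,(1+\eta)\rho)$, and it
passes with probability at least $7/10$ by Proposition~\ref{prop:success}. In that event the returned
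values satisfy
\[
 \lambda_f\Big(\sum_ia_i\Big)<(1+10\eta)(1+\eta)\rho\le(1+\epsilon)\rho .
\]

All arithmetic is rational. A state is specified by the chosen input values and the number of
barrier moves, so bit lengths do not compound between iterations. We implement each random choice
with exponentially small error, which keeps the success probability above $2/3$.

Finally, put $E=\eta^{-1}\sqrt L\log^2(L/\eta)$. If $E\le L$, then~\eqref{eq:cost} is polynomial in
$m/\eta$. Otherwise $L<\eta^{-2}\log^4(L/\eta)$. This forces $\log L=O(\log(1/\eta))$ and
$E=O(\eta^{-2}\log^4(1/\eta))$. Each run has at most $m+R$ iterations, so the stated time bound
follows.
\end{proof}

\section{Partitions, dependent choices, and lifts}\label{sec:applications}

Each application combines the rounding theorem with a known bound on a largest root. All inputs are
rational and $0<\epsilon\le1$. The algorithms are randomized and succeed with probability at least
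$2/3$.

\subsection{Spectral partitions}

Suppose that PSD matrices $A_i$ sum to $I$ and have traces at most $\delta$. The largest root
of~\eqref{eq:mu} is then at most $(1+\sqrt\delta)^2$~\cite[Theorem~5.1]{MSS2}. If all ranks are at
most two and $\delta<1/2$, it is at most $1+2\sqrt{\delta(1-\delta)}$~\cite[Theorem~1.5]{BCMS}.

\begin{corollary}[Kadison--Singer bounds]\label{cor:partitions}
For fixed $\epsilon$, the following can be found in polynomial time.
\begin{enumerate}[label=(\roman*)]
\item For $X_i$ as in Theorem~\ref{thm:main} with $\sum_i\E X_i=I$ and $\E\Tr X_i\le\delta$, an
outcome whose sum has norm at most $(1+\epsilon)(1+\sqrt\delta)^2$.
\item For PSD matrices with $\sum_{i=1}^mA_i=I$ and $\Tr A_i\le\delta$, and for $k\le m$, a partition
into $k$ parts whose sums have norm at most $(1+\epsilon)(k^{-1/2}+\sqrt\delta)^2$.
\item For rank-one matrices as in (ii) with $\delta<1/4$, a partition into two parts whose sums are
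within $\sqrt{2\delta(1-2\delta)}+\epsilon$ of $I/2$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) is immediate. For (ii), let $X_i$ place $kA_i$ in one of $k$ diagonal blocks, chosen
uniformly, and apply (i) with trace bound $k\delta$. For (iii), take $k=2$. Then $\E X_i=A_i\oplus A_i$
has rank two and trace at most $2\delta$, so the second root bound applies. The two parts sum to $I$,
so an upper bound on each is a lower bound on the other.
\end{proof}

\subsection{Strongly Rayleigh measures}

The stable form of the theorem also handles dependent choices. A random $n$-subset $S$ of $[m]$ is
\emph{strongly Rayleigh} if $g(z)=\E\prod_{i\in S}z_i$ is stable. Weighted random spanning trees are
an example. Let $B_1,\ldots,B_m$ be rank-one PSD matrices with sum $I$. Anari and Oveis
Gharan~\cite{AO} show that $\E\det(xI-\sum_{i\in S}B_i)$ is real-rooted. They bound its largest root
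$\rho_g\in[0,1]$ by $4\delta+2\delta^2$, where $\delta=\max_i\Pr(i\in S)+\max_i\Tr B_i$.

\begin{proposition}[Dependent rounding]\label{prop:SR}
Suppose $g$ can be evaluated in polynomial time. For fixed $\epsilon$, we can find in polynomial time
a set $S$ in the support with $\|\sum_{i\in S}B_i\|\le\rho_g+\epsilon$.
\end{proposition}
\begin{proof}
Put $h=\epsilon/3$ and let $x>\rho_g$. The polynomial
\[
 f(z,z')=\det\Big((x+h)I+\sum_iz_iB_i\Big)\;g\big((1-h^2)\one+z'\big)
\]
is admissible. Let $\xi_i$ be the unit vector of $z_i$ with probability $h$, and that of $z_i'$
otherwise. On multi-affine polynomials,
\[
 1-a\partial_i-b\partial_i'=(1-a\partial_i)(1-b\partial_i')(1-ab\,\partial_i\partial_i'),
\]
and the first two factors are translations. For $0<t\le1$, apply this with $a=th$ and $b=t(1-h)$. Put
$c=1-h^2-t(1-h)\ge h(1-h)$ and $\kappa=t^2h(1-h)/c\le1$. Since
$\prod_{i\in H}\partial_ig(c\one)=c^{n-|H|}\Pr(H\subseteq S)$, we obtain
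\[
 t^mp_{[m]}(1/t)=c^n\,\E\det\Big((x+h-th)I-\kappa\sum_{i\in S}B_i\Big)>0 .
\]
So all roots of $p_{[m]}$ are below one.

Apply Theorem~\ref{thm:stable} with accuracy $h^2$. Its output satisfies $f(-t\sum_ia_i)>0$ for
$0\le t\le1-h^2$, so neither factor of $f$ vanishes on this segment. Let $H$ be the set of indices that
chose $z_i$. The first factor gives $\|\sum_{i\in H}B_i\|<(x+h)/(1-h^2)$. The second, at $t=1-h^2$, gives
$g(\one_H)>0$. Deleting elements of $H$ for as long as this positivity can be maintained produces a set
in the support.

Try all positive multiples $x\le1+h$ of $h$, and keep the smallest for which both conclusions hold. One
of these multiples lies in $(\rho_g,\rho_g+h]$, and $(\rho_g+2h)/(1-h^2)\le\rho_g+3h$.
\end{proof}

\subsection{Graph lifts}

Let $G=(V,E)$ be a connected simple graph of maximum degree $\Delta\ge1$, with its edges oriented
arbitrarily. A $k$-lift assigns a $k\times k$ permutation matrix $\Pi_e$ to each edge. Its new
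eigenvalues are those of its adjacency operator $A_\Pi$ on maps $\phi:V\to\one^\perp\subset\R^k$. For
uniform independent permutations, Hall, Puder, and Sawin~\cite{HPS} prove that $\E\det(xI-A_\Pi)$ is
real-rooted. They show that its largest root $\rho_k(G)$ is at most the spectral radius of the universal
cover of $G$. Since $A_\Pi$ has trace zero, $0\le\rho_k(G)\le\Delta$.

\begin{proposition}[Lifts of a given graph]\label{prop:lifts}
For fixed $k\ge2$, $\Delta$, and $\epsilon$, we can find in polynomial time a $k$-lift with
$\lambda_{\max}(A_\Pi)\le\rho_k(G)+\epsilon$.
\end{proposition}
\begin{proof}
Apply the swaps $(j,j+1)$ for $j=1,\ldots,k-1$ in order, independently with probabilities
$(k-j)/(k-j+1)$. This sends $1$ to a uniform position. By induction, a uniform permutation is a product
of $\ell=\binom k2$ independent factors, each a fixed swap or the identity. Subdivide each edge into
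$\ell$ segments carrying these factors $\tau$. On maps from the subdivided graph to $\one^\perp$, define
the quadratic form
\[
 H_x(\phi)=\sum_{v\in V}(x-\deg v)\|\phi_v\|^2
 +\ell\sum_{\text{segments }uv}\|\phi_v-\tau_{uv}\phi_u\|^2 .
\]
Minimizing over the subdivision vertices leaves the form of $xI-A_\Pi$. Up to an orthogonal change of
variables, the eliminated block is positive definite and independent of the factors. Hence $\det H_x$ is
a fixed positive multiple of $\det(xI-A_\Pi)$.

By the parallelogram law, $H_x=Q_x-X$, where $X(\phi)=\ell\sum\|\phi_v+\tau_{uv}\phi_u\|^2$. The form $Q_x$
has weight $x+(2\ell-1)\deg v$ at $v\in V$ and weight $4\ell$ at each subdivision vertex. A swap is a
reflection, so each segment contributes to $X$ a deterministic PSD form and one random rank-one PSD form.
In a rational basis, $X$ is thus a sum of independent rational rank-one matrices, some of them constant.

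For $x>0$ use~\eqref{eq:det} with $Q=Q_x$ and one variable for each value of each summand. Then
$t^mp_{[m]}(1/t)=\E\det(Q_x-tX)$. The largest root of $p_{[m]}$ is continuous in $x$. It is below one for
$x>\Delta$, where every $H_x$ is positive definite. It cannot equal one for $x>\rho_k(G)$, so it is below
one throughout that range.

For $\rho_k(G)<x\le2\Delta$, Theorem~\ref{thm:stable} with accuracy $\epsilon'=\epsilon/(12\ell^2\Delta)$
therefore finds factors with $H_x\succeq-\epsilon'Q_x$. Evaluate this at the minimizing extension of a unit
vector $\phi$ on $V$. Its value at a subdivision vertex is a convex combination of isometric images of the
two endpoint values. So $Q_x$ is at most $6\ell^2\Delta$ on the extension, and
$\lambda_{\max}(A_\Pi)\le x+\epsilon/2$. Try all multiples $x$ of $\epsilon/2$ in $(0,2\Delta]$, and keep the
smallest for which the output passes this test.
\end{proof}

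\section{Randomized repair at the matching-polynomial bound}\label{sec:repair}

For signings, a separate argument gives polynomial dependence on $1/\epsilon$ with no restriction on the
degree. Let $G=(V,E)$ be a simple graph with $n$ vertices and at least one edge. For $K\subseteq V$, let
$M_K(z)$ be the sum of $(-z)^{|M|}$ over the matchings $M$ of $G[K]$. The matching polynomial
$\mu_G(x)=x^nM_V(x^{-2})$ has real roots, symmetric about zero~\cite{HL}. Let $\rho(\mu_G)$ be the largest.
By~\cite{MSS1}, some signing has $\lambda_{\max}(A_s)\le\rho(\mu_G)$.

We recall the one-sided algorithm of~\cite[Section~6]{JSS} at radius $r$. It maintains a signed induced
subgraph $G[K]$ with $Q_K=I-A_K/r\succ0$, where $A_K$ is its signed adjacency matrix. Beginning with
$K=\emptyset$, it calls $\textsc{Fill}(v)$ for the vertices in a fixed order. An \emph{attempt} of
$\textsc{Fill}(v)$ proposes uniform signs on the edges from $v$ to $K$, and accepts them with probability
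$(\det Q_{K+v}/\det Q_K)_+$. Acceptance adds $v$ to $K$ and ends the call. On rejection, the call deletes a
neighbor $u\in K$ chosen with probability proportional to $(Q_K^{-1})_{uu}$, runs $\textsc{Fill}(u)$, and
makes another attempt.

A \emph{history} lists the results of the first several attempts, including the deleted vertices but not
the signs. We use one result of that paper~\cite[Lemma~6.7]{JSS}: at any radius $r$, each history with $j$
rejections has probability at most $r^{-2j}$.

\begin{theorem}[Repair above the largest matching root]\label{thm:repair}
Let $0<\epsilon\le1$ and $r\ge(1+\epsilon)\rho(\mu_G)$. The repair algorithm almost surely returns a signing
with $\lambda_{\max}(A_s)<r$. Its number of attempts $\mathsf T$ satisfies, for integers $t\ge n$,
\[
 \Pr(\mathsf T>t)\le(1+1/\epsilon)^{n/2}(1+\epsilon)^{-(t-n)/2},\qquad
 \E\,\mathsf T=O\big(n\epsilon^{-1}\log(2/\epsilon)\big).
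\]
\end{theorem}
\begin{proof}
We count all histories consistent with the recursion, whether or not they have positive probability. Let
$Y_{K,v}(z)$ count the completed calls $\textsc{Fill}(v)$ that start from $K$, with weight $z$ per rejection.
Every recursive call restores the set $K$, so
\[
 Y_{K,v}=\Big(1-z\sum_{u\in K,\ u\sim v}Y_{K-u,u}\Big)^{-1}.
\]
This is the continued fraction of Godsil's path tree~\cite{Godsil}. The recurrence
$M_{K+v}=M_K-z\sum_{u\in K,\,u\sim v}M_{K-u}$ gives $Y_{K,v}=M_K/M_{K+v}$ by induction on $|K|$. The product over
the $n$ outer calls telescopes. Complete histories therefore have generating function
\[
 \frac1{M_V(z)}=\prod_{\nu>0,\ \mu_G(\nu)=0}\frac1{1-z\nu^2}.
\]

As in~\cite{JSS}, appending acceptances maps the histories of length $t$ injectively to complete histories
with the same number $j$ of rejections. After $t$ attempts $|K|=t-2j$, so $j\ge(t-n)/2$. Take
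$z=(1+\epsilon)/r^2$. Then $z\nu^2\le1/(1+\epsilon)$ for each of the at most $n/2$ positive roots. Since
$r^{-2j}=z^j(1+\epsilon)^{-j}$,
\[
 \Pr(\mathsf T>t)\le\frac{(1+\epsilon)^{-(t-n)/2}}{M_V(z)}
 \le(1+1/\epsilon)^{n/2}(1+\epsilon)^{-(t-n)/2}.
\]
Summing the minimum of this bound and one gives the expectation.
\end{proof}

The root need not be known. Since $1\le\rho(\mu_G)\le n$, we can try a geometric sequence of rational radii,
cut off each run using the tail bound, and keep the smallest successful radius. This gives
$\lambda_{\max}(A_s)<(1+\epsilon)\rho(\mu_G)$ with high probability, in time polynomial in $n$ and $1/\epsilon$.

\section{Discussion and conclusion}\label{sec:discussion}

Theorem~\ref{thm:stable} separates bounding a largest root from finding an outcome. Its proof uses two
properties beyond interlacing: the variables can be rounded in any order, and $p_K'$ is the sum of the
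polynomials $p_{K-i}$. Together they show that either some variable can be rounded from coarse information or
a small move of the barrier reduces the potential. An abstract interlacing family need not have these
properties, so the algorithm of~\cite{AOSS} remains more general.

Two questions remain. The first is whether the dependence on $1/\epsilon$ can be made polynomial, as it is for
signings. In our algorithm the exponential cost arises only in the extrapolation. By~\eqref{eq:cost}, the time
is still polynomial for $\epsilon\ge(\log m)^{-c}$ with any fixed $c<1/2$. For partitions whose trace bound tends
to zero quickly with the input size, this accuracy is insufficient, and our theorem does not
replace~\cite{EJ,Kathuria,SY,JSS}. The second question is derandomization. We use randomness to estimate the
loads and also to control $\Phi_q$ without computing it. A deterministic algorithm along these lines would have to
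replace both uses.

\end{document}
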